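\documentclass[a4paper,11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\df}{def}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bV}{\mathbf V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
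\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fB}{\mathfrak B}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\Rig}{\mathsf{(R)}}

\title[Reduced products over arbitrary filters]{On isomorphisms of metric reduced products of symmetric groups over arbitrary filters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, consistently with $\ZFC$, all isomorphisms between metric reduced products of symmetric groups are trivial, for all filters at once, provided that the degrees grow faster than logarithmically. In particular, it is consistent that for every nonprincipal ultrafilter $\cU$ all automorphisms of the universal sofic group $\prod_\cU(\Sym(n),d)$ are inner. The same holds for the algebraic ultraproducts.
\end{abstract}

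\maketitle

\section{Introduction}

Equip the symmetric group $\Sym(r)$ with the normalized Hamming metric
\[d(\sigma,\tau)=\tfrac1r\,|\{i:\sigma(i)\neq\tau(i)\}|.\]
A sequence of degrees $k=(k_n)_n$ and a filter $\cF$ on $\N$ give rise to a metric reduced product $\Sym_\cF[k]$, see Section~\ref{sec:def}. The best known case is that of $k_n=n$ and a nonprincipal ultrafilter. These are the \emph{universal sofic groups} of Elek and Szab\'o \cite{ES}, whose countable subgroups are exactly the countable sofic groups. They fall into at least continuum many isomorphism types \cite{AT}, and their automorphisms preserve all conjugacy classes \cite{Pa}. Whether the automorphisms are inner depends on set theory: under the continuum hypothesis $\CH$, each of these groups has outer automorphisms \cite[Corollary 2.6.7]{CL}.

Rigidity has so far been obtained for particular filters. For the cofinite filter, De Bondt and Thom \cite{DT24} proved that all isomorphisms are trivial under the open coloring axiom and a fragment of Martin's axiom. They asked whether, consistently, \emph{some} ultrafilter gives a universal sofic group with only inner automorphisms \cite[Question 4.4]{DT24}. They recently answered this positively in \cite{DT26}, where they obtain a dense set of such ultrafilters. Like the earlier theorem of L\"ucke and Thomas \cite{LT} on algebraic ultraproducts, their proof uses the special ultrafilters that Shelah \cite{Sh3} constructed in Cohen extensions. Neither Cohen extensions nor Martin's axiom can give rigidity for all ultrafilters. Indeed, L\"ucke and Shelah \cite{LS} showed that if the real line is not covered by fewer than $2^{\aleph_0}$ meager sets, then some algebraic ultraproduct $\prod_\cU\Sym(n)$ has an outer automorphism.

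Our main result, Theorem~\ref{th.main}, removes the choice of the filter. We construct a model of $\ZFC$ in which \emph{every} isomorphism $\Sym_\cF[k]\to\Sym_\cG[l]$ is trivial, for \emph{all} filters $\cF,\cG$ and all sequences $k,l$ that grow faster than $\log n$. Here a trivial isomorphism is one that relabels the coordinates, adds or removes a negligible number of points, and conjugates. In this model all the groups $\prod_\cU(\Sym(n),d)$ have only inner automorphisms, and we know exactly which of them are isomorphic. The algebraic ultraproducts $\prod_\cU\Sym(n)$ also have only inner automorphisms, so the hypothesis of L\"ucke and Shelah cannot be dropped. Some restriction on the degrees is necessary: Proposition~\ref{prop.slow} gives a non-rigid metric ultraproduct in $\ZFC$.

The proof has a set-theoretic and a combinatorial half. The plan of iterating a tree forcing and reflecting an isomorphism to an intermediate model follows Farah and Shelah \cite{FS}. Shelah \cite{Sh1} had earlier used tree forcings to distinguish certain ultraproducts of finite graphs for all ultrafilters. In such arguments each coordinate is usually much larger than all earlier ones together. We cannot arrange this, since an arbitrary filter need not contain a sparse set. Our forcing therefore yields only weak information: the image of a random sequence of subsets lies, in most coordinates, in a measurably chosen list of subexponential length. The combinatorial half shows in $\ZFC$ that this is enough. The polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT} turns the lists into linear maps over $\F_2$. A rank computation then finds the coordinates, and the stability theorem of \cite{DT24}, which rests on work of Becker and Chapman \cite{BC}, finishes the proof.

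\section{The basic setup}

\subsection{Metric reduced products}\label{sec:def}
By a \emph{filter} we mean a proper filter on $\N$ that contains the cofinite sets. A statement holds for \emph{$\cF$-most} $n$ if it holds on a set in $\cF$. Logarithms are to base $2$. A sequence $k=(k_n)_n$ of integers $\geq2$ is \emph{admissible} if $k_n/\log n\to\infty$. Finitely many terms never matter, so we count $(n)_n$ as admissible. Except in Proposition~\ref{prop.slow}, all sequences of degrees are admissible. In particular,
\begin{equation}\label{eq.sum}
\textstyle\sum_n2^{-ck_n}<\infty\quad\text{for every }c>0.
\end{equation}
We put $X_k=\prod_n\Sym(k_n)$ and
\[\Sym_\cF[k]=X_k\big/\{g:\textstyle\lim_\cF d(g_n,1)=0\}.\]
This group carries the metric $d_\cF([g],[h])=\limsup_\cF d(g_n,h_n)$.

We identify $\F_2^r$ with the power set of $\{1,\dots,r\}$ and put $d(v,w)=|v+w|/r$. A ball of radius $\eps\leq1/2$ has at most $2^{\mathrm H(\eps)r}$ elements, where $\mathrm H$ is the binary entropy. The compact group $\Omega_k=\prod_n\F_2^{k_n}$ carries its Haar probability measure. The group $\Sym_\cF[k]$ acts on the Boolean algebra
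\[\fB_\cF[k]=\Omega_k\big/\{w:\textstyle\lim_\cF|w_n|/k_n=0\}.\]
Let $\supp[g]\in\fB_\cF[k]$ be the class of the sequence of the sets of points moved by $g_n$. Every element of $\fB_\cF[k]$ is the support of an element of order at most two.

\begin{lemma}\label{lem.theta}
For every group isomorphism $\varphi\colon\Sym_\cF[k]\to\Sym_\cG[l]$ there is a Boolean isomorphism $\theta\colon\fB_\cF[k]\to\fB_\cG[l]$ with
\[\theta(\supp g)=\supp\varphi(g)\quad\text{and}\quad\theta(gw)=\varphi(g)\theta(w)\]
for all $g\in\Sym_\cF[k]$ and $w\in\fB_\cF[k]$.
\end{lemma}

\begin{proof}
We use the following reconstruction theorem \cite[Theorem 384D]{Fr}. Suppose that two groups act faithfully on complete Boolean algebras, and that each nonzero element of either algebra supports an involution of the respective group. Then every isomorphism between the groups is conjugation by an isomorphism between the algebras.

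An element $g$ acts trivially below the complement of $\supp g$. By $3$-coloring cycles, every nonzero $b\leq\supp g$ contains a nonzero $c$ disjoint from $gc$. So the action is faithful, and $\supp g$ is the support of $g$ as an automorphism of the completion of $\fB_\cF[k]$. The theorem gives an equivariant isomorphism of the completions. It preserves supports, and hence maps $\fB_\cF[k]$ onto $\fB_\cG[l]$.
\end{proof}

From now on $\varphi$ denotes such an isomorphism and $\theta$ the induced map. For $A\subseteq\N$, let $1_A$ be the class of the sequence that is full on $A$ and empty elsewhere. These are exactly the elements fixed by the whole group. Hence $\theta(1_A)$ is again of the form $1_{A'}$.

\subsection{Trivial isomorphisms}
For $\sigma\in\Sym(r)$ we define $\sigma\updownarrow\Sym(s)$ as in \cite{DT24}: add fixed points if $s\geq r$, and take the first return map to $\{1,\dots,s\}$ if $s<r$. A \emph{rearrangement} between $(k,\cF)$ and $(l,\cG)$ is a map $f\colon\N\to\N$ that is injective on a set in $\cG$ and satisfies
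\[\cF=\{A:f^{-1}[A]\in\cG\}\quad\text{and}\quad\textstyle\lim_\cG k_{f(n)}/l_n=1.\]
It induces an isomorphism
\[\psi_f\colon\Sym_\cF[k]\to\Sym_\cG[l],\qquad[g]\mapsto[(g_{f(n)}\updownarrow\Sym(l_n))_n].\]

\begin{definition}
An isomorphism is \emph{trivial} if it is the composition of some $\psi_f$ with an inner automorphism.
\end{definition}

For the cofinite filter this is \cite[Definition 2.4]{DT24}. By Kat\v etov's lemma \cite{Ka}, the set of points moved by a map $f\colon\N\to\N$ splits into three sets $N_i$ with $N_i\cap f^{-1}[N_i]=\emptyset$. Consequently,
\begin{equation}\label{eq.kat}
\text{if $f^{-1}[A]=A$ modulo $\cG$ for all $A$, then $f(n)=n$ for $\cG$-most $n$.}
\end{equation}

\section{Proof of the main result}

\subsection{Isomorphisms of approximate product form}
This subsection and the next use no forcing.

\begin{definition}
We say that $\varphi$ is of \emph{$\eps$-product form} if there are $\pi\colon\N\to\N$ and maps $h_n\colon\Sym(k_{\pi(n)})\to\Sym(l_n)$ such that
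\[d_\cG\big(\varphi[g],[(h_n(g_{\pi(n)}))_n]\big)\leq\eps\quad\text{for all }g\in X_k.\]
\end{definition}

We need the following qualitative form of \cite[Theorem 3.2]{DT24}.

\begin{theorem}\label{th.stab}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $r,s\geq1/\delta$, and let $h\colon\Sym(r)\to\Sym(s)$ have $\delta$-dense image and satisfy $d(h(\sigma\tau),h(\sigma)h(\tau))\leq\delta$ for all $\sigma,\tau$. Then $|r/s-1|\leq\eps$, and there is $\alpha\in\Sym(s)$ with $d(h(\sigma),\alpha(\sigma\updownarrow\Sym(s))\alpha^{-1})\leq\eps$ for all $\sigma$.
\end{theorem}

\begin{proposition}\label{prop.product}
If $\varphi$ and $\varphi^{-1}$ are of $\eps$-product form for every $\eps>0$, then $\varphi$ is trivial.
\end{proposition}

\begin{proof}
Let $\pi$ and $(h_n)_n$ be witnesses for $\varphi$ and some $\eps<1/2$, and let $\theta(1_A)=1_{A'}$. Choose $g_m$ without fixed points for $m\in A$ and trivial otherwise. Then $\varphi[g]$ has a representative $g'$ such that $g'_n$ has no fixed points for $n\in A'$. If $\pi(n)\notin A$, then $h_n(g_{\pi(n)})=h_n(1)$. Comparing with $\varphi(1)=1$, we see that for $\cG$-most $n$, $\pi(n)\notin A$ implies $d(g'_n,1)<1$. So $A'\subseteq\pi^{-1}[A]$ modulo $\cG$. The same holds for the complement of $A$, whence
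\[\theta(1_A)=1_{\pi^{-1}[A]}\quad\text{for all }A\subseteq\N.\]
In particular, $A\in\cF$ if and only if $\pi^{-1}[A]\in\cG$. Let $\pi'$ be a corresponding map for $\varphi^{-1}$. By \eqref{eq.kat}, $\pi'\pi(n)=n$ for $\cG$-most $n$ and $\pi\pi'(m)=m$ for $\cF$-most $m$. Hence $\pi$ is injective on a set in $\cG$, and modulo $\cG$ it does not depend on the choice of witnesses. By injectivity, every element of $\prod_n\Sym(k_{\pi(n)})$ agrees for $\cG$-most $n$ with some $(g_{\pi(n)})_n$. We may therefore choose test permutations independently for each $n$.

For $j\geq3$ let $(h^j_n)_n$ be a witness for $\eps=1/j$, with this map $\pi$. Writing $d_\infty$ for the uniform distance, we get $\limsup_\cG d_\infty(h_n^i,h_n^j)\leq1/i+1/j$. For $n\geq3$, let $j(n)$ be the largest $j\leq n$ such that $d_\infty(h^i_n,h^j_n)\leq3/i$ whenever $3\leq i\leq j$. Then $\lim_\cG j(n)=\infty$, so the maps $h_n=h_n^{j(n)}$ satisfy $\varphi[g]=[(h_n(g_{\pi(n)}))_n]$ for all $g$. Since $\varphi$ is multiplicative and surjective, testing on the worst permutations in each coordinate shows that, for every $\delta>0$, the hypotheses of Theorem~\ref{th.stab} hold for $\cG$-most $h_n$. Thus $\pi$ is a rearrangement, and $\varphi$ is $\psi_\pi$ followed by a conjugation.
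\end{proof}

\subsection{Predictable isomorphisms}
The next definition records what the forcing will provide.

\begin{definition}
We call $\varphi$ \emph{predictable} if for every $\delta>0$ there are Borel maps $S_n$, assigning to each $w\in\Omega_k$ a set $S_n(w)\subseteq\F_2^{l_n}$ of size at most $2^{\delta l_n}$, with the following property. For almost every $w$ and every representative $v$ of $\theta[w]$, we have $v_n\in S_n(w)$ for $\cG$-most $n$.
\end{definition}

Note that $S_n(w)$ may depend on all coordinates of $w$, and that no regularity is assumed of the filters.

For a subset $\Gamma$ of a finite $\F_2$-vector space, let $E(\Gamma)$ be the number of solutions of $a+b=c+e$ in $\Gamma$. We use two theorems, for $K\geq2$ and with absolute implied constants.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers, see \cite[Section 2.5]{TV}.) If $E(\Gamma)\geq|\Gamma|^3/K$, then some $\Gamma'\subseteq\Gamma$ satisfies $|\Gamma'|\geq K^{-O(1)}|\Gamma|$ and $|\Gamma'+\Gamma'|\leq K^{O(1)}|\Gamma'|$.
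\item (Polynomial Freiman--Ruzsa, \cite[Theorem 1.2]{GGMT}.) If $\Gamma\neq\emptyset$ and $|\Gamma+\Gamma|\leq K|\Gamma|$, then $\Gamma$ is covered by at most $2K^{12}$ cosets of a subspace of size at most $|\Gamma|$.
\end{itemize}
Their combination is familiar from linearity testing \cite{Sa}. We need a version for lists.

\begin{lemma}\label{lem.list}
There is an absolute constant $C$ with the following property. Let $A,W$ be finite $\F_2$-vector spaces, let $K\geq2$, and let $S(w)\subseteq W$ have size at most $K$ for each $w\in A$. Then there is a set $\cA$ of at most $K^C$ affine maps $A\to W$ such that all but a proportion $1/K$ of the pairs $(w,w')$ satisfy the following: if $v\in S(w)$, $v'\in S(w')$ and $v+v'\in S(w+w')$, then $v=a(w)$ for some $a\in\cA$.
\end{lemma}

\begin{proof}
Let $\Gamma=\{(w,v):v\in S(w)\}$, so that $|\Gamma|\leq K|A|$. As long as the graph of some affine map contains at least $K^{1-C}|A|$ of the remaining points of $\Gamma$, remove these points and put the map into $\cA$. This stops after at most $K^C$ steps and leaves a set $\Gamma_0$.

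Suppose that the conclusion fails. Then at least $|A|^2/K$ pairs in $\Gamma_0\times\Gamma$ have their sum in $\Gamma$. Two applications of the Cauchy--Schwarz inequality give
\[E(\Gamma_0)^{1/2}E(\Gamma)^{1/2}\geq\frac{(|A|^2/K)^2}{|\Gamma|}\geq K^{-3}|A|^3.\]
As $E(\Gamma)\leq K^3|A|^3$, we get $E(\Gamma_0)\geq K^{-9}|A|^3\geq K^{-12}|\Gamma_0|^3$ and $|\Gamma_0|\geq K^{-3}|A|$. By the two theorems above, there is a subspace $U\leq A\times W$ with $|U|\leq K|A|$, one of whose cosets contains at least $K^{-O(1)}|A|$ points of $\Gamma_0$. The fibers of $\Gamma$ have size at most $K$, so the projection of $U$ to $A$ has size at least $K^{-O(1)}|A|$. Hence its kernel has size at most $K^{O(1)}$, and the coset is covered by $K^{O(1)}$ graphs of affine maps. One of these graphs contains at least $K^{-O(1)}|A|$ points of $\Gamma_0$. The implied constant does not depend on $C$, so this is a contradiction for $C$ large.
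\end{proof}

\begin{lemma}\label{lem.linear}
Let $\varphi$ be predictable and $\eta>0$. There are continuous linear maps $L_n\colon\Omega_k\to\F_2^{l_n}$ and sets $D_n\subseteq\F_2^{l_n}$ with $|D_n|\leq2^{\eta l_n}$ such that, for every $w\in\Omega_k$ and every representative $v$ of $\theta[w]$,
\[v_n+L_nw\in D_n\quad\text{for $\cG$-most }n.\]
\end{lemma}

\begin{proof}
Take lists $S_n$ for $\delta=\eta/(8C+3)$, put $K_n=2^{\delta l_n}$, and ignore the finitely many $n$ with $K_n<2$. After changing $S_n$ on a set of measure at most $2^{-n}$, we may assume that it depends on finitely many coordinates. By the Borel--Cantelli lemma this preserves its defining property. Lemma~\ref{lem.list} now gives a set $\cA_n$ of at most $K_n^C$ continuous affine maps $\Omega_k\to\F_2^{l_n}$. By \eqref{eq.sum}, almost every pair $(w,w')$ is exceptional for only finitely many $n$.

The quotient map $\Omega_l\to\fB_\cG[l]$ has an $\F_2$-linear section. So there is a linear map $u\colon\Omega_k\to\Omega_l$, not necessarily measurable, with $[u(w)]=\theta[w]$. For almost every pair $(w,w')$ and $\cG$-most $n$, the vectors $u(w)_n$, $u(w')_n$ and their sum lie in $S_n(w)$, $S_n(w')$ and $S_n(w+w')$, respectively. By Fubini's theorem, for all $w$ in a conull set we can thus fix $a_{w,n}\in\cA_n$, defined for $\cG$-most $n$, with $u(w)_n=a_{w,n}(w)$.

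Let $a,a',a''\in\cA_n$. The affine map
\[(w,w')\mapsto a(w)+a'(w')+a''(w+w')\]
takes at least $|\im(a+a')|$ values, as one sees on the diagonal. So it vanishes with probability at most $1/|\im(a+a')|$. The probability that it vanishes for some triple with $|\im(a+a')|>K_n^{3C+1}$ is therefore at most $1/K_n$. By Borel--Cantelli and the linearity of $u$, almost every pair $(w,w')$ satisfies
\[|\im(a_{w,n}+a_{w',n})|\leq K_n^{3C+1}\quad\text{for $\cG$-most }n.\]
Fix $w'$ such that this holds for almost every $w$. Let $L_n$ be the linear part of $a_{w',n}$, or $0$ if the latter is undefined. Let $D'_n$ be the union of those sets $\im(a+L_n)$, $a\in\cA_n$, that have size at most $K_n^{3C+1}$. Then $|D_n'|\leq K_n^{4C+1}$, and for almost every $w$ we have $u(w)_n+L_nw\in D'_n$ for $\cG$-most $n$.

Every element of $\Omega_k$ is a sum of two elements of any given conull set. So we may take for $D_n$ the $\eps$-neighborhood of $D'_n+D'_n$, where $0<\eps\leq1/2$ and $\mathrm H(\eps)\leq\delta$.
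\end{proof}

\begin{proposition}\label{prop.rank}
A predictable isomorphism is of $\eps$-product form for every $\eps>0$.
\end{proposition}

\begin{proof}
Let $0<\eta<1/9$ and take $L_n,D_n$ from Lemma~\ref{lem.linear}. If $\rk L_n<(1-\eta)l_n$, we can choose $v_n\notin\im L_n+D_n$. Since $\theta$ is surjective, it follows that $\rk L_n\geq(1-\eta)l_n$ for $\cG$-most $n$.

Suppose that $\varphi[g]=[g']$ and $\theta[B]=[B']$. Consider the coordinatewise linear operators $aw=g(w\cap B)$ on $\Omega_k$ and $bv=g'(v\cap B')$ on $\Omega_l$. If $v$ represents $\theta[w]$, then $bv$ represents $\theta[aw]$. Hence, for every $w$ and $\cG$-most $n$,
\[(L_na+b_nL_n)w=(b_nv_n+L_naw)+b_n(v_n+L_nw)\in D_n+b_nD_n.\]
If $L_na+b_nL_n$ has rank greater than $3\eta l_n$, then a random $w$ is mapped into $D_n+b_nD_n$ with probability at most $2^{-\eta l_n}$. By \eqref{eq.sum}, for some $w$ this happens for only finitely many such $n$. Thus
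\begin{equation}\label{eq.rank}
\rk(L_na+b_nL_n)\leq3\eta l_n\quad\text{for $\cG$-most }n.
\end{equation}
As $\varphi$ and $\theta$ are surjective, $g'$ and $B'$ can be prescribed arbitrarily. Choosing a counterexample in each coordinate where there is one, we conclude that $\cG$-most $n$ have the following property: for \emph{every} operator $b_n\colon v\mapsto\sigma(v\cap J)$ on $\F_2^{l_n}$ there is a coordinatewise linear operator $a$ on $\Omega_k$ with $\rk(L_na+b_nL_n)\leq3\eta l_n$.

Fix such an $n$ with $\rk L_n\geq(1-\eta)l_n$. For $M\subseteq\N$, let $W_M$ be the image under $L_n$ of the space of sequences that vanish outside $M$. This space is invariant under $a$, so $\dim(W_M+b_nW_M)\leq\dim W_M+3\eta l_n$ for every $b_n$ as above. Choose $I\subseteq\{1,\dots,l_n\}$ such that restriction to $I$ maps $W_M$ isomorphically onto $\F_2^I$. Choose $J\subseteq I$ of size $\min(|I|,l_n-|I|)$, and $\sigma$ with $\sigma J\cap I=\emptyset$. Then $b_nW_M=\F_2^{\sigma J}$ meets $W_M$ trivially. Therefore, for every $M$,
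\[\dim W_M\leq3\eta l_n\quad\text{or}\quad\dim W_M\geq(1-3\eta)l_n.\]
If the first alternative held for all singletons, it would hold for all finite $M$ by induction, because $6\eta<1-3\eta$. This is impossible, since $L_n$ has large rank and depends on finitely many coordinates. So there is a coordinate $\pi(n)$ such that the restriction $R_n\colon\F_2^{k_{\pi(n)}}\to\F_2^{l_n}$ of $L_n$ has rank at least $(1-3\eta)l_n$.

For $\sigma\in\Sym(k_{\pi(n)})$, let $h_n(\sigma)$ be a permutation $\tau\in\Sym(l_n)$ that minimizes $\rk(R_n\sigma+\tau R_n)$. For the remaining $n$, define $\pi(n)$ and $h_n$ arbitrarily. Let $\varphi[g]=[g']$. We apply \eqref{eq.rank} with $B$ and $B'$ full, and restrict to the coordinate $\pi(n)$. This gives $\rk((h_n(g_{\pi(n)})+g'_n)R_n)\leq6\eta l_n$, and hence $\rk(h_n(g_{\pi(n)})+g'_n)\leq9\eta l_n$, for $\cG$-most $n$. Finally, permutation matrices $\tau,\tau'$ of size $r$ satisfy
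\[\rk(\tau+\tau')=r-\cyc(\tau^{-1}\tau')\geq\tfrac r2\,d(\tau,\tau'),\]
where $\cyc$ counts cycles, including fixed points. So $\varphi$ is of $18\eta$-product form.
\end{proof}

\subsection{A tree forcing}
Fix $k$. A \emph{tree} is a nonempty set $T\subseteq\bigcup_m\prod_{j<m}\Sym(k_j)$ that is closed under initial segments and in which every node $s$ has a nonempty successor set $T(s)=\{\sigma:s^\frown\sigma\in T\}$. We write $T_s$ for the subtree of nodes comparable with $s$, and $[T]\subseteq X_k$ for the set of branches. Choosing successors uniformly at random defines a probability measure $\mu_T$ on $[T]$.

\begin{definition}
Put
\[\df_m(T)=\sup\Big\{\frac{\log(k_j!/|T(s)|)}{k_j\log k_j}:s\in T,\ |s|=j\geq m\Big\}.\]
The forcing $\bQ_k$ consists of the trees with $\lim_m\df_m(T)=0$, ordered by inclusion. We write $T'\leq_{m,\eta}T$ if $T'\subseteq T$, the two trees have the same nodes of length $m$, and $\df_m(T')\leq\df_m(T)+\eta$.
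\end{definition}

Stronger conditions are smaller, and $\dot x\in X_k$ denotes the generic branch. If we shrink the successor sets of a condition at each level $m$ by a factor of at most $2^{O(k_m)}$, then we still have a condition. This includes factors that are polynomial in $m$.

\begin{lemma}\label{lem.positive}
If $T\in\bQ_k$ and $K\subseteq[T]$ is compact with $\mu_T(K)>0$, then there is a condition $T'\leq T$ with $[T']\subseteq K$.
\end{lemma}

\begin{proof}
Let $c=\mu_T(K)$. Let $T'$ consist of the nodes all of whose initial segments $t$ satisfy $\mu_{T_t}(K)\geq c/(|t|+1)$. If $s\in T'$ has length $m$, then
\[\frac c{m+1}\leq\frac{|T'(s)|}{|T(s)|}+\frac c{m+2}.\]
So $T'$ is a condition. Its branches lie in $K$ because $K$ is closed.
\end{proof}

A condition \emph{reads} a name $\dot a$ if it forces $\dot a=f(\dot x\res j)$ for some $j$ and some ground model function $f$. The next proof is the usual bigness argument for tree forcings, compare \cite{RS}.

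\begin{lemma}\label{lem.read}
Suppose that $k_j\geq1/\eta$ for all $j\geq m$. For every $T\in\bQ_k$ and every name $\dot a$ for an element of the ground model, some condition $T'\leq_{m,\eta}T$ reads $\dot a$. Consequently, $\bQ_k$ is proper and $\omega^\omega$-bounding.
\end{lemma}

\begin{proof}
Let $\delta=\df_m(T)+\eta$. Call a node $s\in T$ with $|s|\geq m$ \emph{good} if some condition $R\leq T_s$ with $\df_{|s|}(R)\leq\delta$ reads $\dot a$, and \emph{bad} otherwise. If at least half of the immediate successors of $s$ are good, then the union of their witnesses shows that $s$ is good.

Suppose that $s$ is bad. Starting from $s$ and keeping only bad successors, we obtain a condition. Let $R$ be a stronger condition that decides $\dot a$, and let $t\in R$ be an extension of $s$ with $\df_{|t|}(R)\leq\delta$. Then $R_t$ shows that $t$ is good, a contradiction. Hence all nodes of length $m$ are good, and we let $T'$ be the union of their witnesses.

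Now suppose that $m_0<m_1<\cdots$ and that, for all large $i$,
\begin{equation}\label{eq.fusion}
\df_{m_i}(T_i)\leq2^{-i}\quad\text{and}\quad T_{i+1}\leq_{m_i,2^{-i}}T_i.
\end{equation}
In $\bigcap_iT_i$, a node with length in $[m_i,m_{i+1})$ has the same successors as in $T_{i+1}$. So the intersection is a condition. Given countably many names for ordinals, we can thus read all of them, and each then has only finitely many possible values. Taking the $T_i$ inside a given countable elementary submodel proves properness, and taking the values of a name for a function proves the bounding property.
\end{proof}

The following lemma is the reason for the definition of $\bQ_k$. A permutation carries about $k_m\log k_m$ bits, so we can afford to prescribe the $k_m$ bits of the image of one subset.

\begin{lemma}\label{lem.fiber}
For every $T\in\bQ_k$ there are $B\in\Omega_k$, a sequence $\eps_m\to0$ and conditions $T^w\leq T$, depending continuously on $w\in\Omega_k$, with the following property. For almost every $w$ and $\mu_{T^w}$-almost every $x$,
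\[d(x_mB_m,w_m)\leq\eps_m\quad\text{for all but finitely many }m.\]
\end{lemma}

\begin{proof}
Fix a node $s\in T$ of length $m$, and write $r=k_m$, $\delta=\df_m(T)$ and $\gamma=\delta+2/\log r$. Let $\sigma,\tau$ be independent uniform elements of $T(s)$. Since $\sum_{\rho\in\Sym(r)}r^{\cyc(\rho)}=r(r+1)\cdots(2r-1)$, we have
\[\mathbb E\,r^{\cyc(\sigma^{-1}\tau)}\leq\frac{r!}{|T(s)|}\binom{2r-1}r\leq r^{\delta r}4^r.\]
Jensen's inequality with exponent $1/\log r$ gives $\mathbb E\,2^{\cyc(\sigma^{-1}\tau)}\leq2^{\gamma r}$. Let $\lambda$ be the law of $(b,\sigma b)$, where $b\in\F_2^r$ is uniform and independent of $\sigma$. A permutation $\rho$ fixes exactly $2^{\cyc(\rho)}$ subsets, so
\[\sum_{b,z}\lambda(b,z)^2=4^{-r}\,\mathbb E\,2^{\cyc(\sigma^{-1}\tau)}\leq4^{-r}2^{\gamma r}.\]
The set $Z=\{(b,z):\lambda(b,z)\geq4^{-r}/2\}$ has $\lambda(Z)\geq1/2$. By Cauchy--Schwarz, its density in $\F_2^{2r}$ is at least $2^{-\gamma r}/4$.

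Define $\eps_m>0$ by $4\cdot2^{\gamma r}e^{-\eps_m^2r/2}=(m+1)^{-2}$. This number does not depend on $s$, and $\eps_m\to0$ by admissibility. Call $(b,z)$ \emph{rich} for $s$ if
\[|\{\sigma\in T(s):d(\sigma b,z)\leq\eps_m\}|\geq2^{-r-1}|T(s)|.\]
Every pair that differs from an element of $Z$ in at most $\eps_mr$ bits is rich. By the bounded differences inequality \cite{McD}, two subsets of $\F_2^N$ that are at least $t$ bits apart have densities with product at most $e^{-t^2/N}$. So a uniformly random pair fails to be rich for $s$ with probability at most $(m+1)^{-2}$.

We now define $B_m$ and the trees $T^w$ by recursion on the level. For $s\in T^w$ of length $m$, let $T^w(s)=\{\sigma\in T(s):d(\sigma B_m,w_m)\leq\eps_m\}$ if $(B_m,w_m)$ is rich for $s$, and $T^w(s)=T(s)$ otherwise. Each $T^w$ is a condition. Choose $w$ at random and then $x$ according to $\mu_{T^w}$. The node $x\res m$ is independent of $w_m$, and its law is determined by $B_0,\dots,B_{m-1}$. By averaging, we can choose $B_m$ so that $(B_m,w_m)$ fails to be rich for $x\res m$ with probability at most $(m+1)^{-2}$. The lemma follows from Borel--Cantelli and Fubini.
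\end{proof}

\subsection{Iterating the forcing}
Let $(k^\alpha)_{\alpha<\gamma}$ be a family of admissible sequences in the ground model. Let $\bP_\gamma$ be the countable support iteration of the forcings $\bQ_{k^\alpha}$, with generic branches $\dot x_\alpha\in X_{k^\alpha}$. For a finite set $F\subseteq\gamma$, write $q\leq_{F,m,\eta}p$ if $q\leq p$ and $q\res\alpha$ forces $q(\alpha)\leq_{m,\eta}p(\alpha)$ for all $\alpha\in F$. A condition \emph{reads} a name \emph{from $F$} if it forces the name to be a ground model function of $(\dot x_\alpha\res j)_{\alpha\in F}$, for some $j$. The fusion below follows the pattern of \cite{BL}.

\begin{lemma}\label{lem.step}
Suppose that $k^\alpha_j\geq1/\eta$ for $\alpha\in F$ and $j\geq m$. Let $p\in\bP_\gamma$ and let $\dot a$ be a name for an element of the ground model. Then there are $q\leq_{F,m,\eta}p$ and $m'$ such that:
\begin{enumerate}
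\item $q$ reads $\dot a$ from $F$;
\item for each $\alpha\in F$, the condition $q\res\alpha$ reads from $F\cap\alpha$ the set of nodes of $q(\alpha)$ of length $m$, and it forces $\df_{m'}(q(\alpha))\leq\eta/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|F|$, for all $\gamma$ at once. If $F$ is empty, we simply decide $\dot a$. Otherwise let $\alpha=\max F$. Choose $\bP_{\alpha+1}$-names $\dot r,\dot b$ such that $p\res(\alpha+1)$ forces the following: $\dot r\in\bP_\gamma$ is a condition below $p$ that decides $\dot a$ to be $\dot b$, and $\dot r\res(\alpha+1)$ lies in the generic filter.

Apply Lemma~\ref{lem.read} in the $\bP_\alpha$-extension. We obtain a name $\dot T\leq_{m,\eta}p(\alpha)$ for a condition that reads $(\dot r,\dot b)$ by means of a finite function $\dot f$. Let $\dot m$ name an integer with $\df_{\dot m}(\dot T)\leq\eta/2$. The triple formed by $\dot f$, $\dot m$ and the $m$-th level of $\dot T$ is forced to lie in the ground model. Apply the induction hypothesis to this triple, $p\res\alpha$ and $F\cap\alpha$ to obtain $q\res\alpha$. Increase the resulting $m'$ beyond the finitely many possible values of $\dot m$. Put $q(\alpha)=\dot T$, and for $\xi>\alpha$ let $q(\xi)$ be a name for $\dot r(\xi)$. Since $q\res(\alpha+1)$ leaves only finitely many possibilities for $\dot r$, the support of $q$ is countable. Finally, $q$ forces $\dot r$ into the generic filter, and so it forces $\dot a=\dot b$.
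\end{proof}

We now extend Lemma~\ref{lem.positive} to the iteration. Assume that $\gamma\geq1$.

\begin{proposition}\label{prop.measure}
Let $p\in\bP_\gamma$, and let $\dot y$ be a name for an element of a countable product $Y$ of finite sets. There are $T\in\bQ_{k^0}$ and Borel probability measures $\nu_x$ on $Y$, depending weak$^*$ continuously on $x\in X_{k^0}$, with the following property. If $T'\leq T$ is a condition, $K\subseteq Y$ is compact and $\inf_{x\in[T']}\nu_x(K)>0$, then some condition below $p$ forces $\dot x_0\in[T']$ and $\dot y\in K$.
\end{proposition}

\begin{proof}
Starting from $q_0=p$, use Lemma~\ref{lem.step} to choose $q_{i+1}\leq_{F_i,m_i,2^{-i}}q_i$ that reads $\dot y_i$ and satisfies (2). Here the finite sets $F_i\ni0$ increase, and by bookkeeping their union $\Sigma$ contains the supports of all $q_i$. The integer $m_{i+1}>m_i$ is chosen above the $m'$ of the lemma and large enough for the next step. For every $\alpha\in\Sigma$, the trees $q_i(\alpha)$ are then forced to satisfy \eqref{eq.fusion} for all large $i$. So $q(\alpha)=\bigcap_iq_i(\alpha)$ defines a condition $q$ below all $q_i$. Put $T=q(0)$.

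Let $X=\prod_{\alpha\in\Sigma}X_{k^\alpha}$, and let $\dot z=(\dot x_\alpha)_{\alpha\in\Sigma}$ be the generic point of $X$. By construction, $q$ forces $\dot y=y(\dot z)$ for a continuous map $y\colon X\to Y$. Moreover, for each $\alpha\in\Sigma$ and each node $s$ there is a locally constant function $z\res\alpha\mapsto c_{\alpha,s}(z\res\alpha)$, whose values are nonempty subsets of $\Sym(k^\alpha_{|s|})$, such that $q\res\alpha$ forces: if $s\in q(\alpha)$, then its successor set is $c_{\alpha,s}(\dot z\res\alpha)$. Choosing successors uniformly from these sets defines a measure $\mu_\alpha(z\res\alpha)$ on $X_{k^\alpha}$. At the generic point it is forced to equal $\mu_{q(\alpha)}$.

Let $f\colon X\to\mathbb R$ be locally constant, so that it depends on finitely many coordinates. If none of them is above $\alpha\in\Sigma$, let $I_\alpha f$ be the result of integrating out the coordinate $\alpha$ against $\mu_\alpha(z\res\alpha)$. This is a locally constant function of $z\res\alpha$. For $\xi\leq\gamma$, define $E_\xi f$ by repeatedly integrating out the largest coordinate $\geq\xi$ on which the function depends. These coordinates decrease, so the process stops. Integrating out a coordinate on which a function does not depend changes nothing. Hence $E_\xi$ is linear, positive and unital. The following are immediate from the definition:
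\begin{enumerate}
\item[(a)] $E_\xi=I_\xi E_{\xi+1}$ for $\xi\in\Sigma$, and $E_\xi=E_{\xi+1}$ for $\xi\notin\Sigma$;
\item[(b)] if $\lambda\leq\gamma$ is a limit, then $E_\xi f=E_\lambda f$ for all large $\xi<\lambda$, because $E_\lambda f$ depends on only finitely many coordinates.
\end{enumerate}
Let $\nu_x$ be the measure with $\nu_x(O)=E_1(\mathbf 1_O\circ y)(x)$ for all clopen $O\subseteq Y$.

Suppose that $\nu_x(K)\geq c>0$ for all $x\in[T']$. Write $K$ as a decreasing intersection of clopen sets $O_j$, and put $f_j=\mathbf 1_{O_j}\circ y$. Choose $\eta_\alpha>0$ for $\alpha\in\Sigma$ with total sum less than $c$, and put $c_\xi=c-\sum_{\alpha\in\Sigma\cap\xi}\eta_\alpha$. We construct $q'\leq q$ with support in $\Sigma$ and $q'(0)=T'$ such that, for $1\leq\xi\leq\gamma$,
\[q'\res\xi\Vdash E_\xi f_j(\dot z\res\xi)\geq c_\xi\ \text{ for all }j.\]
For $\xi=1$ this holds by assumption. Limit stages follow from (b), and coordinates outside $\Sigma$ from (a).

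Let $0<\alpha\in\Sigma$ and work in the $\bP_\alpha$-extension below $q'\res\alpha$. The function $e(x)=\inf_jE_{\alpha+1}f_j(\dot z\res\alpha,x)$ is upper semicontinuous with values in $[0,1]$. By (a) and monotone convergence, $\int e\,d\mu_{q(\alpha)}\geq c_\alpha$. So the compact set $\{x\in[q(\alpha)]:e(x)\geq c_{\alpha+1}\}$ has measure at least $\eta_\alpha$. Lemma~\ref{lem.positive} gives a condition $q'(\alpha)\leq q(\alpha)$ with all its branches in this set, as required.

For $\xi=\gamma$ we obtain that $q'$ forces $f_j(\dot z)>0$ for all $j$, that is, $\dot y\in K$.
\end{proof}

An \emph{extension} of $\varphi$ in a larger model is an isomorphism $\varphi^*\colon\Sym_{\cF^*}[k]\to\Sym_{\cG^*}[l]$ with two properties. The ground model sets in the filters $\cF^*$ and $\cG^*$ are exactly the members of $\cF$ and $\cG$, and $\varphi^*[g]=[g']$ whenever $\varphi[g]=[g']$ in the ground model. Since $\theta$ is determined by supports, the induced map $\theta^*$ then extends $\theta$.

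\begin{proposition}\label{prop.extend}
Let $k^0=k$. If some $p\in\bP_\gamma$ forces that $\varphi$ has an extension, then $\varphi$ is predictable in the ground model.
\end{proposition}

\begin{proof}
Let $\dot y\in X_l$ name a representative of $\varphi^*[\dot x_0]$. Take $T$ and $\nu_x$ from Proposition~\ref{prop.measure}, and then $B$, $\eps_m$ and $T^w$ from Lemma~\ref{lem.fiber}. Let $B'$ represent $\theta[B]$, and put $\nu^w=\int\nu_x\,d\mu_{T^w}(x)$. Given $\delta>0$, choose $0<\eps\leq1/2$ with $\mathrm H(\eps)<\delta$ and define the Borel maps
\[S_n(w)=\big\{z\in\F_2^{l_n}:\nu^w\{y:d(y_nB'_n,z)<\eps\}\geq(n+1)^{-2}\big\}.\]
Summing over $z$ gives $|S_n(w)|\leq(n+1)^22^{\mathrm H(\eps)l_n}$. This is at most $2^{\delta l_n}$ for large $n$, and we replace the finitely many other lists by $\emptyset$.

Let $w$ belong to the conull set of Lemma~\ref{lem.fiber}, let $v$ represent $\theta[w]$, and put $A=\{n:v_n\notin S_n(w)\}$. For $n_0$ large, the compact set
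\[K=\{y:d(y_nB'_n,v_n)\geq\eps\text{ for all }n\in A\text{ with }n\geq n_0\}\]
has $\nu^w(K)>0$. Hence, for suitable $c>0$ and $m_0$, the compact set
\[\{x\in[T^w]:\nu_x(K)\geq c\text{ and }d(x_mB_m,w_m)\leq\eps_m\text{ for all }m\geq m_0\}\]
has positive $\mu_{T^w}$-measure. By Lemma~\ref{lem.positive}, it contains $[T']$ for some condition $T'\leq T^w$. So a condition below $p$ forces $\dot x_0\in[T']$ and $\dot y\in K$. It then forces $[\dot x_0][B]=[w]$, and therefore
\[[\dot yB']=\varphi^*[\dot x_0]\,\theta^*[B]=\theta^*[w]=[v].\]
Together with $\dot y\in K$, this forces $\N\setminus A\in\cG^*$. As $A$ lies in the ground model, $\N\setminus A\in\cG$.
\end{proof}

\subsection{Main result}
Let $\Rig$ be the following statement: \emph{for all filters $\cF,\cG$ and all admissible sequences $k,l$, every group isomorphism $\Sym_\cF[k]\to\Sym_\cG[l]$ is trivial.}

\begin{theorem}\label{th.main}
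Every model of $\ZFC+\CH$ has a proper forcing extension in which $\Rig$ holds. In particular, $\Rig$ is consistent relative to $\ZFC$.
\end{theorem}

\begin{proof}
Let $\bV$ satisfy $\CH$. Split the ordinals below $\omega_2$ of cofinality $\omega_1$ into stationary sets $Z_k$, one for each admissible $k\in\bV$. Put $k^\beta=k$ for $\beta\in Z_k$, and choose the other $k^\beta$ arbitrarily. Force with $\bP_{\omega_2}$, and let $\bV_\beta$, for $\beta\leq\omega_2$, be the resulting models. We use the following standard facts about countable support iterations of length $\omega_2$, over a model of $\CH$, of proper $\omega^\omega$-bounding forcings of size continuum (see \cite{Ab}, and \cite{BS,FS} for the reflection argument).
\begin{enumerate}
\item $\bP_{\omega_2}$ is proper, $\omega^\omega$-bounding and $\aleph_2$-cc. In particular, the sets $Z_k$ remain stationary.
\item $\bV_{\omega_2}$ is a generic extension of $\bV_\beta$ by the countable support iteration of the $\bQ_{k^\alpha}$, $\beta\leq\alpha<\omega_2$, as computed in $\bV_\beta$.
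\item For every $R\subseteq H(\omega_1)$ in $\bV_{\omega_2}$ there is a club in $\omega_2$ such that, for all its members $\beta$ of cofinality $\omega_1$, we have $R\cap\bV_\beta\in\bV_\beta$ and $(H(\omega_1)^{\bV_\beta},\in,R\cap\bV_\beta)\prec(H(\omega_1),\in,R)$.
\end{enumerate}

Work in $\bV_{\omega_2}$, and let $\varphi\colon\Sym_\cF[k]\to\Sym_\cG[l]$ be an isomorphism. We first arrange that $k,l\in\bV$. The function $N(r)=|\{n:k_n\leq r\}|$ satisfies $N(r)\leq2^{o(r)}$. Bounding both $N$ and the rate in this estimate, we find $N^*>N$ in $\bV$ with $N^*(r)\leq2^{o(r)}$. The nondecreasing sequence $k^*\in\bV$ that lists each $r\geq2$ exactly $N^*(r)$ times is admissible, and $k=k^*\circ e$ for some injection $e$. So we may replace $k$ by $k^*$ and $\cF$ by $\{A:e^{-1}[A]\in\cF\}$. This relabeling does not affect triviality. We treat $l$ in the same way.

Let $R$ code $\cF$, $\cG$ and the relation $\varphi[g]=[g']$, and choose $\beta\in Z_k$ as in (3). Then $\varphi$ restricts to an isomorphism $\varphi_\beta\in\bV_\beta$ between the reduced products over $\cF\cap\bV_\beta$ and $\cG\cap\bV_\beta$, and $\varphi$ is an extension of $\varphi_\beta$. By (2) and Proposition~\ref{prop.extend}, $\varphi_\beta$ is predictable in $\bV_\beta$. Borel maps and Borel null sets are coded by reals, so predictability is a first order property of $(H(\omega_1),\in,R)$. Hence $\varphi$ is predictable. The same argument applies to $\varphi^{-1}$. By Propositions~\ref{prop.rank} and~\ref{prop.product}, $\varphi$ is trivial.
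\end{proof}

\begin{corollary}\label{cor.metric}
Assume $\Rig$. Let $\cU,\cV$ be nonprincipal ultrafilters and let $k,l$ be admissible.
\begin{enumerate}
\item All automorphisms of $\Sym_\cU[k]$ are inner. In particular, this holds for every universal sofic group $\prod_\cU(\Sym(n),d)$.
\item $\Sym_\cU[k]\cong\Sym_\cV[l]$ if and only if there is a rearrangement between $(k,\cU)$ and $(l,\cV)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eq.kat}, a rearrangement between $(k,\cU)$ and itself is the identity on a set in $\cU$. This gives (1), and (2) is immediate.
\end{proof}

The algebraic ultraproducts, which we denote by $\prod^{\rm alg}$, inherit this rigidity.

\begin{corollary}\label{cor.alg}
Assume $\Rig$. Let $\cU,\cV$ be nonprincipal ultrafilters and let $k,l$ be admissible. Every isomorphism $\Phi\colon\prod^{\rm alg}_\cU\Sym(k_n)\to\prod^{\rm alg}_\cV\Sym(l_n)$ is induced by a rearrangement $f$ with $k_{f(n)}=l_n$ for $\cV$-most $n$, followed by a conjugation. In particular, the groups $\prod^{\rm alg}_\cU\Sym(n)$ have only inner automorphisms, and they are pairwise non-isomorphic for distinct $\cU$.
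\end{corollary}

\begin{proof}
For large $r$, the natural action of $\Sym(r)$ is uniformly interpretable in the group without parameters: the transpositions are definable, and a point is coded by two transpositions that share it. Thus $\Phi$ is conjugation by a bijection $F\colon P\to Q$, where $P=\prod_\cU\{1,\dots,k_n\}$ and $Q=\prod_\cV\{1,\dots,l_n\}$. An element has nonzero image in the metric ultraproduct if and only if finitely many translates of its support cover $P$. So $\Phi$ induces an isomorphism $\varphi$ of the metric ultraproducts. By $\Rig$, after relabeling we may assume that $\cU=\cV$ and that $\varphi[g]=[(h_n(g_n))_n]$ for some maps $h_n$.

Let $c$ be given by a sequence of full cycles, and fix $o\in P$. The centralizer of $c$ acts regularly on $P$, so the centralizer of $\Phi(c)$ acts regularly on $Q$. By \L o\'s's theorem, the same holds in $\cU$-most factors. Let $c_x$ be the element of the first centralizer that maps $o$ to $x$, and let $c'_y$ be the element of the second that maps $F(o)$ to $y$. These families are ultraproducts of families $(c_{n,i})_i$ and $(c'_{n,j})_j$, and $\Phi(c_x)=c'_{F(x)}$. Distinct elements of a regular permutation group have distance $1$. So for every $x=[(x_n)_n]$ and $\cU$-most $n$, the $n$-th coordinate of $F(x)$ is the unique $j$ with $d(c'_{n,j},h_n(c_{n,x_n}))<1/2$. Therefore $F$ is an ultraproduct of maps, and $\cU$-most of them are bijections.
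\end{proof}

We close with a $\ZFC$ result in the opposite direction. It adapts the back-and-forth construction of \cite{LS}, with free Boolean generators in place of Cohen reals.

\begin{proposition}\label{prop.slow}
There are an ultrafilter $\cU$ and a non-admissible sequence $k$ with $\lim_\cU k_n=\infty$ such that $\Sym_\cU[k]$ has an outer automorphism.
\end{proposition}

\begin{proof}
We index by pairs $(i,j)$ with $i\geq2$, and put $k_{ij}=i$. Let $\mathbb B$ be the completion of the free Boolean algebra on $\mathfrak c=2^{\aleph_0}$ generators. It has size $\mathfrak c$, and each of its elements involves only countably many generators. An independent family of size $\mathfrak c$ and Sikorski's extension theorem give an epimorphism $\rho\colon\mathcal P(\N)\to\mathbb B$. Call a set $A$ of pairs \emph{large} if $\rho\{j:(i,j)\in A\}\neq0$ for infinitely many $i$. For tuples in $\Sym(i)$, let $\equiv_t$ denote agreement on all formulas of quantifier rank at most $t$ in the relational language of groups. We construct enumerations $(g^\xi)_{\xi<\mathfrak c}$ and $(h^\xi)_{\xi<\mathfrak c}$ of $X_k$ such that, for every $t$ and every finite $F\subseteq\mathfrak c$, the set
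\[A_{F,t}=\{(i,j):(g^\xi_{ij})_{\xi\in F}\equiv_t(h^\xi_{ij})_{\xi\in F}\}\]
is large.

At most $i!\,(2^ii^{i/4})^2=o(i!^2)$ pairs in $\Sym(i)^2$ are within $1/4$, in both entries, of a simultaneous conjugate of a given pair. So if $t_i\to\infty$ slowly, then for large $i$ there are two $\equiv_{t_i}$-equivalent pairs that are not related in this way. Use them, for all $j$, as $(g^0_{ij},g^1_{ij})$ and $(h^0_{ij},h^1_{ij})$.

At a later stage $\xi$, bookkeeping prescribes one of the two new elements, say $g^\xi$. The $\rho$-values of the level sets of all the functions $j\mapsto g^\zeta_{ij}$ and $j\mapsto h^\zeta_{ij}$ chosen so far involve fewer than $\mathfrak c$ generators. Choose $h^\xi$ so that all the values $\rho\{j:h^\xi_{ij}=\sigma\}$ are nonzero and involve only new generators. Let $F\subseteq\xi$ be finite. For infinitely many $i$, the section of $A_{F,t+1}$ at $i$ contains a joint level set of $g^\xi$ and the two tuples that has nonzero $\rho$-value. On this set, some $\sigma\in\Sym(i)$ extends the second tuple to one that is $\equiv_t$-equivalent to the first tuple extended by $g^\xi_{ij}$. By independence, the part of this set where $h^\xi_{ij}=\sigma$ still has nonzero $\rho$-value. Thus $A_{F\cup\{\xi\},t}$ is large.

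Let $\cU$ contain all the sets $A_{F,t}$ and all the sets $\{(i,j):i\geq i_0\}$. Then $g^\xi\mapsto h^\xi$ defines an automorphism of the algebraic ultraproduct. As in the proof of Corollary~\ref{cor.alg}, it descends to $\Sym_\cU[k]$. The choice of the first two pairs shows that it is not inner there.
\end{proof}

\section{Open problems and remarks}

\begin{question}
Is $\Rig$ consistent when admissibility is weakened to $\lim_nk_n=\infty$? If not, is $\log n$ the correct threshold?
\end{question}

Our proof does not cover such sequences, and Proposition~\ref{prop.slow} does not settle the question, since its sequence tends to infinity only along the ultrafilter.

\begin{question}
Is it consistent that, for every nonprincipal ultrafilter $\cU$, all automorphisms of the tracial ultraproduct $\prod_\cU M_n(\mathbb C)$ are inner?
\end{question}

For rigidity of tracial reduced products over the cofinite filter, see \cite{DTu}.

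\begin{remark}
By Corollary~\ref{cor.alg} and \cite{LS}, $\Rig$ implies that the real line is covered by fewer than $2^{\aleph_0}$ meager sets. So it fails under Martin's axiom, and in the extension of $L$ by $\aleph_3$ Cohen reals used in \cite{DT26}. On the other hand, Propositions~\ref{prop.product} and~\ref{prop.rank} are theorems of $\ZFC$. They show, for arbitrary filters and admissible sequences, that $\varphi$ is trivial whenever $\theta$ and $\theta^{-1}$ have Haar measurable liftings: take as lists small Hamming balls around the values of the lifting.
\end{remark}

\end{document}
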